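\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=27mm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\PP}{\mathcal P}
\newcommand{\BB}{\mathbb B}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\av}[1]{\left[\!\left[#1\right]\!\right]}
\DeclareMathOperator{\Tr}{Tr}
\title{P\'olya's Neumann bound in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
P\'olya conjectured that the number of Neumann eigenvalues of a domain below a given energy is at least the leading term in Weyl's law. For arbitrary domains in $\R^d$, Kr\"oger's inequality guarantees the fraction $2/(d+2)$ of that term. We obtain the fraction $1-Cd^{-1/5}$ for every open set of finite measure and every energy, with an absolute constant $C$. The optimal fraction therefore tends to one as $d\to\infty$. The estimate also contains a positive boundary term. In all large dimensions, this term gives P\'olya's inequality without any loss for the first $(cd^{7/10})^d$ eigenvalues of every domain. The proof transfers a trace inequality for a separated problem to the counting function by localizing in two coordinates. A block decomposition selects two coordinates for which the transfer is nearly free.
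\end{abstract}
\maketitle

\section{Introduction}

Weyl's law assigns one eigenvalue to each unit cell of phase space. It is an asymptotic statement about a fixed domain at high energy. A basic question in spectral geometry is how much of it survives as an inequality, valid at all energies and independent of the shape.

Let $d\ge2$, and let $\Omega\subset\R^d$ be open with $0<|\Omega|<\infty$. Write $0=\mu_0\le\mu_1\le\cdots$ for the min--max values of $\int_\Omega|\nabla u|^2/\int_\Omega|u|^2$ on $H^1(\Omega)$. These are the Neumann eigenvalues whenever the spectrum is discrete, as it is for bounded Lipschitz domains. With $\omega_d$ the volume of the unit ball, put
\[
 N(\lambda)=\#\{k\ge0:\mu_k<\lambda\},\qquad
 W(\lambda)=\frac{\omega_d|\Omega|}{(2\pi)^d}\,\lambda^{d/2}
 \qquad(\lambda>0).
\]
P\'olya's conjecture for the Neumann problem \cite{Polya54,Polya61} asserts that $N(\lambda)\ge W(\lambda)$. An equivalent form is
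\begin{equation}\label{eq:polya}
 \mu_k\le\Lambda_k:=4\pi^2\left(\frac{k}{\omega_d|\Omega|}\right)^{2/d}
 \qquad(k\ge1).
\end{equation}
Let $r_d$ be the infimum of $N(\lambda)/W(\lambda)$ over all $\Omega$ and $\lambda$. Weyl's law gives $r_d\le1$, and the conjecture says that $r_d=1$. The classical lower bound, due to Kr\"oger \cite{Kroger} (see also \cite{Laptev}), is
\[
 r_d\ge\frac2{d+2}.
\]

This bound tends to zero with the dimension. One may therefore ask whether P\'olya's prediction is even approximately correct when $d$ is large. The difficulty is that Kr\"oger's method is sharp for convex functions of the eigenvalues, while $N$ is the trace of a step function. Moreover, Neumann eigenvalues are not monotone in the domain, so a rough set cannot simply be replaced by a more regular one.

We prove that $r_d\to1$. Thus the Neumann conjecture holds asymptotically in the dimension, uniformly over domains and energies. We do not prove that $r_d=1$ for any fixed $d$.

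\subsection{The uniform counting bound}
The boundary enters through the quantity
\begin{equation}\label{eq:Pdef}
 \PP(\lambda)=\frac1{|\Omega|}\int_\Omega\int_{\R^d\setminus\Omega}
 \frac{e^{-|x-x'|^2/(4t)}}{(4\pi t)^{d/2}}\,dx'\,dx,
 \qquad t=\frac d\lambda.
\end{equation}
It is the probability that a Gaussian step, taken from a uniformly chosen point of $\Omega$, ends outside $\Omega$. In particular $0\le\PP(\lambda)\le1$.

\begin{theorem}[Uniform counting bound]\label{thm:main}
There are absolute constants $c,C>0$ such that
\begin{equation}\label{eq:main}
 N(\lambda)\ge\bigl(1+c\,\PP(\lambda)-Cd^{-1/5}\bigr)\,W(\lambda)
\end{equation}
for every $d\ge2$, every open $\Omega\subset\R^d$ of finite positive measure, and every $\lambda>0$. Consequently,
\[
 1-Cd^{-1/5}\le r_d\le1,\qquad \lim_{d\to\infty}r_d=1.
\]
\end{theorem}

No regularity, connectedness or boundedness of $\Omega$ is assumed. Table~\ref{tab:regimes} lists the resulting bounds. Its last two rows use the isoperimetric estimate of Lemma~\ref{lem:iso}.

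\begin{table}[ht]
\caption{Lower bounds for $N/W$ when $d$ is large. The constants $c,C>0$ are absolute and may differ between rows.}\label{tab:regimes}
\centering
\begin{tabular}{@{}ll@{}}
\toprule
Range of $(\Omega,\lambda)$ & Lower bound for $N/W$\\
\midrule
arbitrary (Kr\"oger) & $2/(d+2)$\\
arbitrary (Theorem~\ref{thm:main}) & $1-Cd^{-1/5}$\\
$\PP\ge Cd^{-1/5}$ & $1$\\
$W\le(cd^{7/10})^d$ & $1$\\
$W\le d^{d/2}$ & $1+c$\\
\bottomrule
\end{tabular}
\end{table}

\subsection{The transfer method}
The plan of the proof resembles that of Lizama's work on high-dimensional Hardy constants \cite{Lizama}. That work first solves a separable problem sharply. It then passes to the nonseparable problem through a continuous family of cutoffs, at a cost that is negligible in high dimension. A splitting of the coordinates into blocks completes the argument. We carry out three loosely analogous steps for a counting function.

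Write $x=(y,z)\in\R^2\times\R^{d-2}$. Freezing the position and the momentum $\theta$ in the $y$ variables produces a pencil $D-|\theta|^2T$ of operators in $z$, with $0\le T\le I$. Since $|\theta|^2$ is uniformly distributed under Lebesgue measure on $\R^2$, the integrated number of positive eigenvalues of this pencil is bounded below by a multiple of $\Tr D$. This trace is linear in the indicator function of $\Omega$, and it reproduces the full Weyl coefficient.

To return to $\Omega$, we localize in the phase space of $y$. In \cite{Lizama} the cutoffs act on $\log|x|$, and Kantorovich's inequality reverses Cauchy--Schwarz on each piece. Here the corresponding role is played by a minorant of the step function that becomes convex after adding a multiple of $t^2$. The cost of localization is then a difference of two Hilbert--Schmidt norms, which Plancherel's theorem evaluates.

The dimension enters at the last step. At energy $\lambda=d$, two balls of radius $\sqrt d$ in momentum space have exponentially small relative overlap unless their centers are at bounded distance. Hence only the Fourier modes of $\mathbf1_\Omega$ with $|\zeta|\lesssim1$ contribute to the cost. Among $\lfloor d/2\rfloor$ disjoint pairs of coordinates, one pair carries at most an $O(1/d)$ share of this contribution.

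\subsection{Individual eigenvalues}
For a superexponentially long initial part of the spectrum, the boundary term in \eqref{eq:main} exceeds the error.

\begin{theorem}[Individual eigenvalues]\label{thm:individual}
There are absolute constants $c,C,d_0>0$ with the following property. If $d\ge d_0$ and $\Omega\subset\R^d$ is open with finite positive measure, then
\begin{align}
 \mu_k&\le\bigl(1+Cd^{-6/5}\bigr)\Lambda_k&&\text{for all }k\ge1,\label{eq:allk}\\
 \mu_k&<\Lambda_k&&\text{for }1\le k\le(cd^{7/10})^d.\label{eq:exactk}
\end{align}
\end{theorem}

For comparison, Kr\"oger's factor in \eqref{eq:allk} is $(1+d/2)^{2/d}=1+2d^{-1}\log d+O(d^{-1})$. Our constants are not optimized, and the results give no new information in low dimensions.

\subsection{Relation to earlier work}
For arbitrary domains, the case $k=1$ of \eqref{eq:polya} follows from the theorem of Szeg\H{o} and Weinberger \cite{Szego,Weinberger}. The case $k=2$ is due to Bucur and Henrot \cite{BucurHenrot}. The full conjecture is known for tiling domains \cite{Polya61,Kellner}, the disk \cite{FLPS}, and higher-dimensional balls and spherical shells \cite{LiBalls,LiShells}, among other special shapes.

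Refinements of Kr\"oger's inequality and further estimates toward the Neumann conjecture appear in \cite{HarrellStubbe,GJL,HJLW}. Frank and Larson \cite{FrankLarson} treat Riesz means of order less than one on convex domains. For the Dirichlet problem, Wang and Xie \cite{WangXie} improve the Berezin--Li--Yau coefficient by studying frequency concentration operators. To our knowledge, no published Neumann bound valid for all domains and energies has a coefficient tending to one.

Several ingredients are classical. The use of two free coordinates to pass from eigenvalue sums to the counting function is Laptev's argument for product domains \cite{Laptev}; its operator-valued form is central in \cite{LaptevWeidl}. The trace computation with plane waves is Kr\"oger's. Our transfer estimate combines the Berezin--Lieb inequality \cite{Berezin,Lieb} with a second-order bound of the type used by Laptev and Safarov \cite{LaptevSafarov}. What is new is that, in high dimension, the product argument applies to every domain with a small error.

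Section~\ref{sec:framework} fixes the notation and the geometric quantities. Section~\ref{sec:pencil} treats the separated problem, and Section~\ref{sec:transfer} transfers the result to $\Omega$. Sections~\ref{sec:blocks} and~\ref{sec:individual} prove Theorems~\ref{thm:main} and~\ref{thm:individual}. The appendix estimates two integrals over intersecting balls.

\section{Geometry and the variational framework}\label{sec:framework}

The quantities $N$, $W$ and $\PP$ are unchanged when $(\Omega,\lambda)$ is replaced by $(s\Omega,s^{-2}\lambda)$. We therefore take $\lambda=d$ and omit the argument. We also assume $d\ge6$ until the end of Section~\ref{sec:blocks}. The letters $c,C$ denote positive absolute constants whose values may change.

For $u\in H^1(\R^d)$, put
\[
 q[u]=\int_\Omega\bigl(d|u|^2-|\nabla u|^2\bigr)\,dx.
\]
If $q$ is positive definite on a subspace $E$, then restriction to $\Omega$ is injective on $E$. The min--max principle gives
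\begin{equation}\label{eq:minmax}
 N\ge\dim E.
\end{equation}
This is the only property of $N$ that we use.

\subsection{The boundary term in Fourier variables}
Let $\chi=\mathbf1_\Omega$ and $\widehat\chi(\zeta)=\int\chi(x)e^{-i\zeta\cdot x}\,dx$. By Plancherel's theorem,
\[
 d\nu(\zeta)=\frac{|\widehat\chi(\zeta)|^2}{(2\pi)^d|\Omega|}\,d\zeta
\]
is a probability measure. The next lemma shows that low frequencies cannot dominate $\PP$. It uses the fact that $\chi$ takes only the values zero and one.

\begin{lemma}\label{lem:doubling}
One has
\[
 \PP=\int\bigl(1-e^{-|\zeta|^2}\bigr)\,d\nu\le8\int\min\{|\zeta|^4,1\}\,d\nu.
\]
\end{lemma}
\begin{proof}
The equality is Plancherel's theorem applied to \eqref{eq:Pdef} with $t=1$. For $v\in\R^d$,
\[
 \|\chi(\cdot+v)-\chi\|_1=\|\chi(\cdot+v)-\chi\|_2^2
 =2|\Omega|\int(1-\cos(\zeta\cdot v))\,d\nu.
\]
By the triangle inequality, the left side at $2v$ is at most twice its value at $v$. Averaging over a centered Gaussian vector $v$ with covariance $2I$ gives $\int(1-e^{-4|\zeta|^2})\,d\nu\le2\PP$. Hence
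\[
 \PP\le3\PP-\int\bigl(1-e^{-4|\zeta|^2}\bigr)\,d\nu=\int\varphi(|\zeta|^2)\,d\nu,
 \qquad\varphi(u)=2-3e^{-u}+e^{-4u}.
\]
We have $\varphi(0)=0$, $\varphi'(0)=-1$, $\varphi''\le16$ and $\varphi\le2$ on $[0,\infty)$. Thus $\varphi(u)\le8\min\{u^2,1\}$.
\end{proof}

\subsection{The transverse momentum ball}
Put $n=d-2$, and write $x=(y,z)$ and $\zeta=(\zeta_y,\zeta_z)$ in $\R^2\times\R^n$. Let
\[
 \BB=\{\xi\in\R^n:|\xi|^2<d\},\qquad\rho=(2\pi)^{-n}|\BB|.
\]
The mean of $d-|\xi|^2$ over $\BB$ is $2d/(n+2)=2$. Slicing the $d$-dimensional ball of radius $\sqrt d$ into disks therefore gives
\begin{equation}\label{eq:weyl}
 W=\frac{|\Omega|}{(2\pi)^d}\,\pi\int_\BB(d-|\xi|^2)\,d\xi=\frac{\rho|\Omega|}{2\pi}.
\end{equation}

A Fourier mode $\omega\in\R^n$ couples the momenta $\xi$ and $\xi-\omega$. Define
\[
 A=d-\xi\cdot(\xi-\omega),\qquad
 \av{F}_\omega=\frac1{|\BB|}\int_{\BB\cap(\BB+\omega)}F\,d\xi.
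\]
In particular $\av1_\omega\le1$.

\begin{lemma}\label{lem:lens}
For every $\omega\in\R^n$,
\begin{equation}\label{eq:lensdecay}
 \av{1+A^2}_\omega\le Ce^{-|\omega|^2/32}.
\end{equation}
Moreover, $\av A_\omega=2(1-J(\omega))$, where
\begin{equation}\label{eq:lensgain}
 c\min\{|\omega|^3,1\}\le J(\omega)\le1.
\end{equation}
\end{lemma}

The proof is in Appendix~\ref{app:lens}. The first estimate will control the cost of localization, and the second will produce the boundary term.

\section{A trace inequality for the separated problem}\label{sec:pencil}

For a compact self-adjoint operator $B$, let $n_+(B)$ be the number of its positive eigenvalues. If $D$ and $T$ are Hermitian matrices with $0<T\le I$, then
\[
 \int_0^\infty n_+(D-sT)\,ds=\Tr\bigl(T^{-1/2}DT^{-1/2}\bigr)_+\ge\Tr D.
\]
We need a version of this inequality that is stable under localization and records a gain when $T$ is smaller than $I$. For $\delta>0$, replace the step function by
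\begin{equation}\label{eq:G}
 G(t)=\begin{cases}
 0,&t\le0,\\
 2t/\delta-t^2/\delta^2,&0\le t\le\delta,\\
 1,&t\ge\delta.
 \end{cases}
\end{equation}
This function is nondecreasing and satisfies $\min\{t_+/\delta,1\}\le G(t)\le\mathbf1_{\{t>0\}}$. Its linear growth to the right of zero is important. Thin parts of $\Omega$ produce arbitrarily small positive eigenvalues, and these cannot be discarded.

\begin{proposition}\label{prop:pencil}
Let $D,T$ be self-adjoint trace-class operators with $0\le T\le I$, and let $0<\delta\le1/16$. Then
\begin{equation}\label{eq:pencil}
 \int_0^\infty\Tr G\!\left(\frac{D-sT}{(1+s)^2}\right)ds
 \ge2\Tr D-\Tr DT-32\delta\Tr T-16\delta\Tr D^2.
\end{equation}
\end{proposition}
\begin{proof}
\emph{Step 1: conjugate the pencil.}
Put $L=(2I-T)^{1/2}$, $D'=LDL$ and $T'=LTL$. Then $0\le T'\le I$ and $\|L\|^2\le2$. Let $e_j(s)$ be the $j$th largest positive eigenvalue of $D'-sT'$, and let $e_j(s)=0$ if there are fewer than $j$. By the min--max principle, $e_j$ is nonincreasing and $1$-Lipschitz.

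The same principle, applied with the substitution $u=Lv$, shows that the $j$th positive eigenvalue of $D-sT$ is at least $e_j(s)/2$. Hence the left side of \eqref{eq:pencil} is at least $\sum_jI_j$, where
\[
 I_j=\int_0^\infty\min\left\{\frac{e_j(s)}{2\delta(1+s)^2},1\right\}ds.
\]

\emph{Step 2: integrate one eigenvalue branch.}
Put $s_0=16\delta\le1$ and $e=e_j(s_0)$. For $0\le s\le s_0$, the integrand is at least $\min\{e/(8\delta),1\}$. This interval contributes at least $\min\{e,16\delta\}$.

For $s_0\le s\le s_0+e$, we have $e_j(s)\ge e-(s-s_0)$ and
\[
 2\delta(1+s)^2\le2\delta(2+e)^2\le16\delta+4\delta e^2.
\]
The integrand therefore equals one on a subinterval of length $(e-16\delta-4\delta e^2)_+$. Adding the two contributions gives
\[
 I_j\ge\min\{e,16\delta\}+(e-16\delta)_+-4\delta e^2=e-4\delta e^2.
\]

\emph{Step 3: sum the branches.}
Since $\Tr D'=2\Tr D-\Tr DT$ and $\Tr T'\le2\Tr T$,
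\[
 \sum_je_j(s_0)\ge\Tr(D'-s_0T')\ge2\Tr D-\Tr DT-32\delta\Tr T.
\]
Also $\sum_je_j(s_0)^2\le\sum_je_j(0)^2\le\Tr(D')^2\le4\Tr D^2$. These two bounds prove \eqref{eq:pencil}.
\end{proof}

\section{From traces to counting by phase-space localization}\label{sec:transfer}

We first state the transfer for an arbitrary Hilbert--Schmidt operator. We then apply it to the form $q$ and estimate its main term and its error separately.

\subsection{A transfer estimate on Hilbert spaces}
Let $\HH$ and $\KK$ be separable Hilbert spaces, and let $F_\alpha:\KK\to\HH$ be a measurable family of operators such that
\begin{equation}\label{eq:frame}
 \|F_\alpha\|\le1,\qquad\int F_\alpha F_\alpha^*\,d\alpha\le I.
\end{equation}

\begin{proposition}[Transfer to the counting function]\label{prop:transfer}
Let $B$ be a self-adjoint Hilbert--Schmidt operator on $\HH$, and put $B_\alpha=F_\alpha^*BF_\alpha$. Then
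\[
 \mathcal R:=\Tr B^2-\int\Tr B_\alpha^2\,d\alpha\ge0,
 \qquad
 n_+(B)\ge\int\Tr G(B_\alpha)\,d\alpha-\frac{\mathcal R}{\delta^2}.
\]
\end{proposition}
\begin{proof}
Let $\Psi\ge0$ be convex with $\Psi(0)=0$, and let $(v_j)$ be an orthonormal eigenbasis of $B_\alpha$. The spectral measure of $B$ in the vector $F_\alpha v_j$ has mass at most one. Jensen's inequality, with the missing mass placed at zero, gives
\[
 \ip{F_\alpha v_j}{\Psi(B)F_\alpha v_j}\ge\Psi\bigl(\ip{v_j}{B_\alpha v_j}\bigr).
\]
Summing over $j$, integrating in $\alpha$ and using \eqref{eq:frame}, we obtain the Berezin--Lieb inequality
\[
 \Tr\Psi(B)\ge\int\Tr\Psi(B_\alpha)\,d\alpha.
\]
The choice $\Psi(t)=t^2$ gives $\mathcal R\ge0$.

Next take $\Psi(t)=G(t)+t^2/\delta^2$. On the three intervals in \eqref{eq:G}, this function equals $t^2/\delta^2$, $2t/\delta$ and $1+t^2/\delta^2$, respectively. Its derivative is nondecreasing, so it is convex. Subtract the finite quadratic terms and use $n_+(B)\ge\Tr G(B)$.
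\end{proof}

\subsection{Application to the Neumann form}
Let $\KK$ be the space of functions in $L^2(\R^n)$ whose Fourier transforms vanish outside $\BB$, and put $\HH=L^2(\R^2)\otimes\KK$. Fix $0<\sigma\le1$, and define
\[
 m(\theta)=(1+|\theta|^2)^{-2}\quad(\theta\in\R^2),\qquad
 X=e^{2\sigma^2}(I-\Delta_y)^{-1}.
\]
Thus $X^2=e^{4\sigma^2}m(-i\nabla_y)$, and $X$ maps $\HH$ boundedly into $H^1(\R^d)$. Let $B$ be the bounded self-adjoint operator on $\HH$ with
\[
 \ip f{Bf}=q[Xf].
\]
By \eqref{eq:minmax},
\begin{equation}\label{eq:NB}
 N\ge n_+(B).
\end{equation}

For $\alpha=(a,\theta)\in\R^2\times\R^2$, with measure $d\alpha=(2\pi)^{-2}da\,d\theta$, put
\[
 g(y)=\sqrt{2\sigma^2/\pi}\,e^{-\sigma^2|y|^2},\qquad
 \psi_\alpha(y)=e^{i\theta\cdot y}g(y-a),\qquad
 F_\alpha v=m(\theta)^{1/2}(X^{-1}\psi_\alpha)\otimes v.
\]
The function $g$ is normalized in $L^2(\R^2)$. Its momentum density $\gamma$ is the centered Gaussian with covariance $\sigma^2I$.

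\begin{lemma}\label{lem:frame}
The family $F_\alpha$ satisfies \eqref{eq:frame}.
\end{lemma}
\begin{proof}
With $s=|\theta|^2$, direct differentiation gives
\[
 \Delta m=\frac{16s-8}{(1+s)^2}\,m\le8m,\qquad
 \Delta(m^{-1})=8+16s\le8m^{-1}.
\]
Convolution with $\gamma$ is the heat semigroup at time $\sigma^2/2$. Gronwall's inequality therefore yields $\gamma*m^{\pm1}\le e^{4\sigma^2}m^{\pm1}$. It follows that
\[
 \|F_\alpha\|^2=e^{-4\sigma^2}m(\theta)\,(\gamma*m^{-1})(\theta)\le1.
\]
By Plancherel's theorem in $a$, the operator $\int F_\alpha F_\alpha^*\,d\alpha$ is the Fourier multiplier in $y$ with symbol $e^{-4\sigma^2}m^{-1}(\gamma*m)\le1$.
\end{proof}

The localized operators have exactly the form considered in Section~\ref{sec:pencil}. Define the bounded integrable functions
\[
 w_a(z)=\int g(y-a)^2\chi(y,z)\,dy,\qquad
 \widetilde w_a(z)=\int|\nabla g(y-a)|^2\chi(y,z)\,dy,
\]
and let $T_a,D_a$ be the operators on $\KK$ with quadratic forms
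\[
 \ip v{T_av}=\int w_a|v|^2\,dz,\qquad
 \ip v{D_av}=\int w_a\bigl(d|v|^2-|\nabla v|^2\bigr)\,dz-\int\widetilde w_a|v|^2\,dz.
\]
Both are trace class, since $\BB$ is bounded. Also $0\le T_a\le I$, since $0\le w_a\le1$. As $g$ is real, we have $|\nabla\psi_\alpha|^2=|\theta|^2g(\cdot-a)^2+|\nabla g(\cdot-a)|^2$. Hence
\begin{equation}\label{eq:symbol}
 B_\alpha=m(\theta)\bigl(D_a-|\theta|^2T_a\bigr).
\end{equation}

In the next lemma and its applications we use the abbreviations
\[
 h=\zeta_y/2,\qquad Q=A-|\theta|^2+|h|^2,
\]
and the averages $\av{\,\cdot\,}$ are taken at $\omega=\zeta_z$.

\begin{lemma}\label{lem:traces}
The operator $B$ is Hilbert--Schmidt, and
\begin{align}
 \int\Tr T_a\,da&=2\pi W,\qquad\int\Tr D_a\,da=4\pi W(1-\sigma^2),\label{eq:linear}\\
 \int\Tr D_aT_a\,da&=2\pi W\int e^{-|h|^2/\sigma^2}\av{A+|h|^2-2\sigma^2}\,d\nu,\label{eq:DT}\\
 \int\Tr(D_a-|\theta|^2T_a)^2\,da&=2\pi W\int e^{-|h|^2/\sigma^2}\av{(Q-2\sigma^2)^2}\,d\nu,\label{eq:D2}\\
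 \Tr B^2&=\frac{W}{2\pi}\,e^{8\sigma^2}\int\av{\int_{\R^2}m(\theta+h)m(\theta-h)Q^2\,d\theta}\,d\nu.\label{eq:B2}
\end{align}
\end{lemma}
\begin{proof}
\emph{The linear traces.}
Computing in momentum space gives
\[
 \Tr T_a=\rho\int w_a\,dz,\qquad\Tr D_a=\rho\int(2w_a-\widetilde w_a)\,dz.
\]
Integrate in $a$, and use $\|g\|_2^2=1$, $\|\nabla g\|_2^2=2\sigma^2$ and \eqref{eq:weyl}.

\emph{The localized quadratic traces.}
The Fourier transforms of $g^2$ and $|\nabla g|^2$ at $\zeta_y=2h$ are
\[
 e^{-|h|^2/(2\sigma^2)}\qquad\text{and}\qquad(2\sigma^2-|h|^2)e^{-|h|^2/(2\sigma^2)}.
\]
Consider the momentum kernels of $T_a$ and $D_a$ at the pair $(\xi,\xi-\zeta_z)\in\BB\times\BB$. Their Fourier transforms in $a$ are therefore
\[
 (2\pi)^{-n}\widehat\chi(\zeta)e^{-|h|^2/(2\sigma^2)}\qquad\text{and}\qquad
 (2\pi)^{-n}\widehat\chi(\zeta)e^{-|h|^2/(2\sigma^2)}\bigl(A+|h|^2-2\sigma^2\bigr).
\]
Plancherel's theorem in $a$ gives \eqref{eq:DT} and \eqref{eq:D2}. In both formulas the prefactor is
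\[
 (2\pi)^{-2n-2}(2\pi)^d|\Omega||\BB|=\rho|\Omega|=2\pi W.
\]

\emph{The full quadratic trace.}
At the pair of momenta $(\theta+h,\xi)$ and $(\theta-h,\xi-\zeta_z)$, the kernel of $B$ is
\[
 (2\pi)^{-d}\,\widehat\chi(\zeta)\,e^{4\sigma^2}\sqrt{m(\theta+h)m(\theta-h)}\;Q.
\]
Integrating its squared modulus gives \eqref{eq:B2}. Since $Q=A-(\theta+h)\cdot(\theta-h)$, Cauchy--Schwarz yields
\begin{equation}\label{eq:crude}
 \int_{\R^2}m(\theta+h)m(\theta-h)Q^2\,d\theta
 \le\int_{\R^2}\frac{2(1+A^2)\,d\theta}{(1+|\theta+h|^2)(1+|\theta-h|^2)}
 \le2\pi(1+A^2).
\end{equation}
By \eqref{eq:lensdecay}, the right side of \eqref{eq:B2} is finite.
\end{proof}

\subsection{The main term and the localization error}
The linear trace gives the Weyl term, and the difference $\Tr D_a-\Tr D_aT_a$ gives the boundary term.

\begin{proposition}\label{prop:mainterm}
For $0<\delta\le1/16$ and $0<\sigma\le1$,
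\[
 \int\Tr G(B_\alpha)\,d\alpha\ge\bigl(1+c\PP-C\delta-C\sigma^2\bigr)W.
\]
\end{proposition}
\begin{proof}
With $s=|\theta|^2$, the measure $(2\pi)^{-2}d\theta$ becomes $(4\pi)^{-1}ds$. Equation~\eqref{eq:symbol} and Proposition~\ref{prop:pencil} give
\begin{equation}\label{eq:afterpencil}
 \int\Tr G(B_\alpha)\,d\alpha\ge\frac1{4\pi}\int
 \bigl(2\Tr D_a-\Tr D_aT_a-32\delta\Tr T_a-16\delta\Tr D_a^2\bigr)\,da.
\end{equation}
The functions $|h|^2e^{-|h|^2/\sigma^2}$ and $|h|^4e^{-|h|^2/\sigma^2}$ are bounded by $\sigma^2$ and $\sigma^4$, respectively. By \eqref{eq:D2} at $\theta=0$ and \eqref{eq:lensdecay}, we obtain $\int\Tr D_a^2\,da\le CW$. Together with \eqref{eq:linear}, this shows that the last two terms in \eqref{eq:afterpencil} cost at most $C\delta W$.

For the first two terms, \eqref{eq:linear}, \eqref{eq:DT} and Lemma~\ref{lem:lens} give the lower bound
\[
 W\left(1-\frac52\sigma^2+\int\Bigl[1-e^{-|h|^2/\sigma^2}\bigl(1-J(\zeta_z)\bigr)\Bigr]\,d\nu\right).
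\]
The integrand is at least $\max\{1-e^{-|\zeta_y|^2/4},J(\zeta_z)\}$. One of $|\zeta_y|$ and $|\zeta_z|$ is at least $|\zeta|/\sqrt2$, so \eqref{eq:lensgain} bounds this maximum below by $c\min\{|\zeta|^4,1\}$. Lemma~\ref{lem:doubling} completes the proof.
\end{proof}

\begin{proposition}\label{prop:error}
The error in Proposition~\ref{prop:transfer} satisfies
\[
 \mathcal R\le CW\left(\sigma^2+\int b\,d\nu\right),\qquad
 b(\zeta)=\min\left\{\frac{|\zeta_y|^2}{\sigma^2},1\right\}e^{-|\zeta_z|^2/32}.
\]
\end{proposition}
\begin{proof}
By \eqref{eq:symbol}, \eqref{eq:D2} and \eqref{eq:B2}, we have $\mathcal R=(2\pi)^{-1}W\int\av E\,d\nu$, where
\[
 E=e^{8\sigma^2}\int_{\R^2}m(\theta+h)m(\theta-h)Q^2\,d\theta
 -e^{-|h|^2/\sigma^2}\int_{\R^2}m(\theta)^2(Q-2\sigma^2)^2\,d\theta.
\]
In view of \eqref{eq:lensdecay}, it suffices to prove
\begin{equation}\label{eq:E}
 E\le C(1+A^2)\left(\sigma^2+\min\left\{\frac{|h|^2}{\sigma^2},1\right\}\right).
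\end{equation}
If $|h|\ge\sigma$, discard the second integral and use \eqref{eq:crude}.

Suppose that $|h|\le\sigma$. With $s=|\theta|^2$, the largest eigenvalue of the Hessian of $\log m$ is $4(s-1)/(1+s)^2\le1/2$. Consequently,
\[
 e^{8\sigma^2}m(\theta+h)m(\theta-h)\le e^{8\sigma^2+|h|^2/2}m(\theta)^2\le(1+C\sigma^2)m(\theta)^2.
\]
We also have $e^{-|h|^2/\sigma^2}\ge1-|h|^2/\sigma^2$ and $|Q^2-(Q-2\sigma^2)^2|\le C\sigma^2(1+Q^2)$. Thus
\[
 E\le C\left(\sigma^2+\frac{|h|^2}{\sigma^2}\right)\int_{\R^2}m(\theta)^2(1+Q^2)\,d\theta.
\]
The last integral is at most $C(1+A^2)$, because $|h|\le1$ and $(1+|\theta|^4)m(\theta)^2$ is integrable on $\R^2$. This proves \eqref{eq:E}.
\end{proof}

Combining \eqref{eq:NB} with Propositions~\ref{prop:transfer}, \ref{prop:mainterm} and~\ref{prop:error}, we find absolute constants $c_1,C_1>0$ such that
\begin{equation}\label{eq:combined}
 \frac NW\ge1+c_1\PP-C_1\left(\delta+\frac{\sigma^2}{\delta^2}\right)-\frac{C_1}{\delta^2}\int b\,d\nu
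\end{equation}
whenever $0<\delta\le1/16$ and $0<\sigma\le1$.

\section{The choice of the coordinate block}\label{sec:blocks}

Any two coordinates can serve as $y$. The quantities $N$, $W$ and $\PP$ do not depend on this choice, so only the last integral in \eqref{eq:combined} changes. We minimize it over disjoint pairs.

\begin{lemma}\label{lem:blocks}
There is an absolute constant $C_2$ such that, for every $0<\sigma\le1$, one of the choices $y=(x_{2i-1},x_{2i})$, $1\le i\le\lfloor d/2\rfloor$, satisfies
\[
 \int b\,d\nu\le\frac{C_2}{d\sigma^2}\,\PP.
\]
\end{lemma}
\begin{proof}
Let $b_i$ be the function $b$ for the $i$th pair, and put $s_i=\zeta_{2i-1}^2+\zeta_{2i}^2$. Then $\sum_is_i\le|\zeta|^2$. If $s_i\le|\zeta|^2/2$, we have
\[
 b_i(\zeta)\le\sigma^{-2}s_i\,e^{-|\zeta|^2/64}.
\]
At most one index has $s_i>|\zeta|^2/2$, and for that index $b_i(\zeta)\le\sigma^{-2}\min\{|\zeta|^2,1\}$. Therefore
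\[
 \sum_ib_i(\zeta)\le\sigma^{-2}\Bigl(|\zeta|^2e^{-|\zeta|^2/64}+\min\{|\zeta|^2,1\}\Bigr)
 \le C\sigma^{-2}\bigl(1-e^{-|\zeta|^2}\bigr).
\]
Integrate against $\nu$, use the identity in Lemma~\ref{lem:doubling}, and take the index with the smallest integral.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put
\[
 K=\frac{2C_1C_2}{c_1},\qquad\delta=\left(\frac Kd\right)^{1/5},\qquad\sigma^2=\delta^3.
\]
Suppose first that $d\ge6$ and $\delta\le1/16$. Choose the pair given by Lemma~\ref{lem:blocks}. The last term of \eqref{eq:combined} is then at most
\[
 \frac{C_1C_2}{d\delta^5}\,\PP=\frac{c_1}2\,\PP
\]
in absolute value. Hence
\[
 \frac NW\ge1+\frac{c_1}2\,\PP-2C_1K^{1/5}d^{-1/5}.
\]
Only finitely many dimensions remain. Since $\PP\le1$, enlarging $C$ makes the right side of \eqref{eq:main} nonpositive in all of them.
\end{proof}

\section{Isoperimetry and individual eigenvalues}\label{sec:individual}

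At a given volume, the boundary term is smallest for a ball. This gives a lower bound in terms of $W$ alone.

\begin{lemma}\label{lem:iso}
For every $d\ge2$, every $\Omega$ and every $\lambda>0$,
\[
 \PP(\lambda)\ge c\min\bigl\{\sqrt d\,W(\lambda)^{-1/d},1\bigr\}.
\]
\end{lemma}
\begin{proof}
Scale to $\lambda=d$. By the Riesz rearrangement inequality \cite[Theorem~3.7]{LiebLoss}, the integral $\int_\Omega\int_\Omega e^{-|x-x'|^2/4}\,dx'\,dx$ does not decrease when $\Omega$ is replaced by a ball of the same volume. We may therefore assume that $\Omega=\{|x|<R\}$.

A Gaussian step from a point with $|x|\ge R-1$ leaves the ball whenever its outward radial component exceeds one. This event has a positive probability independent of $d$. Thus
\[
 \PP\ge c\bigl(1-(1-1/R)_+^d\bigr)\ge c\bigl(1-e^{-d/R}\bigr).
\]
The unit ball contains a cube of side $2/\sqrt d$, so $\omega_d^{2/d}\ge4/d$. It follows that
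\[
 W^{1/d}=\frac{\omega_d^{2/d}R\sqrt d}{2\pi}\ge\frac{2R}{\pi\sqrt d}.
\]
Hence $d/R\ge(2/\pi)\sqrt d\,W^{-1/d}$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:individual}]
Note that $W(\Lambda_k)=k$, and that $N(\lambda)>k$ implies $\mu_k<\lambda$. Let $\varepsilon=Cd^{-1/5}$ be the error in \eqref{eq:main}, and take $d$ large enough that $\varepsilon\le1/2$.

If $\lambda>(1-\varepsilon)^{-2/d}\Lambda_k$, then $N(\lambda)\ge(1-\varepsilon)W(\lambda)>k$. Therefore
\[
 \mu_k\le(1-\varepsilon)^{-2/d}\Lambda_k\le(1+C\varepsilon/d)\Lambda_k,
\]
which is \eqref{eq:allk}.

Next apply Theorem~\ref{thm:main} and Lemma~\ref{lem:iso} at $\lambda=\Lambda_k$. With an absolute constant $c_2>0$, they give
\[
 N(\Lambda_k)\ge k\Bigl(1+c_2\min\bigl\{\sqrt d\,k^{-1/d},1\bigr\}-\varepsilon\Bigr).
\]
Increase $d_0$ so that $\varepsilon<c_2$. The right side then exceeds $k$ whenever $k^{1/d}<c_2\sqrt d/\varepsilon$. This upper limit is a fixed multiple of $d^{7/10}$, and \eqref{eq:exactk} follows.
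\end{proof}

\appendix
\section{Integrals over two intersecting balls}\label{app:lens}

Both estimates in Lemma~\ref{lem:lens} reduce to integrals over a spherical cap. Recall that $d\ge6$ and $n=d-2$.

\begin{proof}[Proof of Lemma~\ref{lem:lens}]
\emph{Step 1: reduce to a cap.}
By rotation invariance, assume $\omega=2re_1$ with $r\ge0$. The map $\xi\mapsto\omega-\xi$ preserves $A$ and $\BB\cap(\BB+\omega)$. It exchanges the parts of this intersection on which $\xi_1>r$ and $\xi_1<r$. The first part is the cap
\[
 \mathcal C_r=\{\xi\in\BB:\xi_1>r\}.
\]
With $U=d-|\xi|^2$, we have $A=U+2r\xi_1$. Hence $0\le A\le U+2\xi_1^2$ on $\mathcal C_r$.

\emph{Step 2: prove the decay estimate.}
Give $\BB$ the uniform probability measure. For $u\ge0$, the probability that $U>u$ is
\[
 (1-u/d)_+^{n/2}\le e^{-u/3}.
\]
The density of $\xi_1$ is proportional to $(1-t^2/d)_+^{(d-3)/2}$. This function is at most $e^{-t^2/4}$ on $\R$ and at least $1/2$ on $[-1,1]$. The normalized density is therefore at most $e^{-t^2/4}$.

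It follows that the means of $U^4$ and $\xi_1^8$ are bounded by absolute constants, and that $\mathcal C_r$ has probability at most $Ce^{-r^2/4}$. Cauchy--Schwarz gives
\[
 \av{1+A^2}_\omega=\frac2{|\BB|}\int_{\mathcal C_r}(1+A^2)\,d\xi\le Ce^{-r^2/8}.
\]
Since $r=|\omega|/2$, this is \eqref{eq:lensdecay}.

\emph{Step 3: evaluate the first moment.}
Put
\[
 f(t)=\int_{\R^{n-1}}(d-t^2-|\xi'|^2)_+\,d\xi'=f(0)(1-t^2/d)_+^{(d-1)/2}.
\]
The mean of $U$ is $2$, so $\int_0^\infty f=|\BB|$. Moreover, $-f'(t)$ is $2t$ times the volume of the section $\{\xi\in\BB:\xi_1=t\}$. Consequently,
\[
 \int_{\mathcal C_r}U\,d\xi=\int_r^\infty f(t)\,dt,\qquad
 \int_{\mathcal C_r}2r\xi_1\,d\xi=rf(r).
\]
Integration by parts now gives $\av A_\omega=2(1-J(\omega))$, with
\[
 J(\omega)=\frac{\int_0^rt|f'(t)|\,dt}{\int_0^\infty f(t)\,dt}.
\]
This quotient is nondecreasing in $r$ and tends to one as $r\to\infty$. The explicit formula for $f$ shows that $\int_0^\infty f\le Cf(0)$ and that $|f'(t)|\ge ctf(0)$ on $[0,1]$. Hence $J(\omega)\ge c\min\{r^3,1\}$, which proves \eqref{eq:lensgain}.
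\end{proof}

\end{document}
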